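\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cstu}{\mathrm C^*_u}
\newcommand{\Orb}{\mathcal{O}rb}
\newcommand{\qOrb}{q\text{-}\mathcal{O}rb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\Homeo}{Homeo}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
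\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title{Lifting homeomorphisms of Higson coronas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a lifting theorem for Higson coronas in ZFC. Let $X$ be a connected graph of bounded degree satisfying an isoperimetric inequality of dimension greater than $6$, or a finitely generated group which is not virtually cyclic. If $Y$ is any connected graph of bounded degree, then every isomorphism $C(\nu X)\to C(\nu Y)$ agrees on each separable subalgebra with one induced by a quasi-isometry.

Under the Continuum Hypothesis, separability cannot be dropped for $\Z^2$. It can always be dropped for nonelementary hyperbolic groups, higher rank symmetric spaces, and mapping class groups: the homeomorphisms of their Higson coronas are exactly the quasi-isometries. We also deduce that the graphs above are determined by the orbit spaces of their Stone--\v{C}ech boundaries, and by the ideal lattices of their uniform Roe algebras.
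\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Several objects of large scale geometry live entirely at infinity. In \cite{BBE}, Braga, Buss, and Exel let the partial translations of a uniformly locally finite metric space $X$ act on $\partial X=\beta X\setminus X$. This gives a chain of quotients
\[\partial X\to\Orb(\partial X)\to\qOrb(\partial X)\to\nu X,\]
passing through the spaces of orbits and quasi-orbits and ending with the Higson corona. They show that separation axioms of the orbit space detect coarse copies of certain model spaces, and that the quasi-orbits form a subspace of the primitive ideal space of the uniform Roe algebra $\cstu(X)$.

Two questions stand behind such results. How much of $X$ survives in these quotients? What symmetries do the quotients have? We answer them for a large class of spaces by working with the smallest quotient, $\nu X$.

\subsection{Higson coronas and set theory}
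In this paper, a \emph{space} is an infinite connected graph of bounded degree with its path metric. A bounded function on a space $X$ is a \emph{Higson function} if the difference of its values at adjacent vertices tends to zero at infinity. The Higson functions modulo $c_0(X)$ form the algebra $C(\nu X)$. Each quasi-isometry $X\to Y$ induces a homeomorphism $\nu X\to\nu Y$.

For general uniformly locally finite metric spaces, the converse is independent of ZFC. Vignati \cite{Vig} showed that, under the forcing axioms $\mathsf{OCA}$ and $\mathsf{MA}_{\aleph_1}$, every homeomorphism of Higson coronas comes from a coarse equivalence (cf.\ the problems in \cite{BP}). Under the Continuum Hypothesis (CH), all unbounded spaces of asymptotic dimension zero have the same corona \cite{Pro}, and Brian and Farah \cite{BF} found continuum many pairwise inequivalent examples of asymptotic dimension one with a common corona. This follows a familiar pattern, going back to Rudin \cite{Rud} and surveyed in \cite{FGVV}: forcing axioms make coronas rigid, and CH gives them an abundance of wild automorphisms.

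\subsection{The lifting theorem}
We show that geometry can take the place of the forcing axioms. A space satisfies $(I_d)$ if there is $c>0$ such that
\[|\partial A|\geq c|A|^{1-1/d}\]
for all finite sets of vertices $A$, where $\partial A$ is the outer vertex boundary. All results in this paper are theorems of ZFC, except for Proposition \ref{Prop.CH}.

\begin{theorem*}[See Theorems \ref{Thm.Wide} and \ref{Thm.Main} below]
Let $X$ be a space satisfying $(I_d)$ for some $d>6$, or a finitely generated group which is not virtually cyclic. Let $Y$ be any space and $\alpha\colon C(\nu X)\to C(\nu Y)$ be a $^*$-isomorphism. For every separable subalgebra $\mathcal A\subseteq C(\nu X)$ there is a quasi-isometry $\psi\colon X\to Y$ such that
\[\alpha(u)\circ\psi=u\ \text{ for all }\ u\in\mathcal A.\]
\end{theorem*}

The first alternative requires no homogeneity. It covers every nonamenable space, and the product of any space with $\Z^7$.

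\subsection{Homeomorphism groups}
The restriction to separable subalgebras is necessary: under CH, $\nu\Z^2$ has $2^{2^{\aleph_0}}$ homeomorphisms (Proposition \ref{Prop.CH}). For many other spaces it can be removed, and the pattern described above breaks down completely. Let $\QI(X)$ be the group of self quasi-isometries of $X$ modulo bounded distance.

\begin{theorem*}[See Corollary \ref{Cor.Examples} below]
The canonical map $\QI(X)\to\Homeo(\nu X)$ is an isomorphism if $X$ is
\begin{enumerate}
\item a nonelementary hyperbolic group,
\item an irreducible symmetric space of noncompact type and rank at least $2$, or
\item a finitely generated group, not virtually cyclic, with $\QI(X)$ countable.
\end{enumerate}
\end{theorem*}

Thus every homeomorphism of the Higson corona of a higher rank symmetric space is induced by an isometry. For the mapping class group of a closed surface of genus at least $3$, the homeomorphism group of the corona is the extended mapping class group. In particular it is countable, even under CH.

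\subsection{Orbit spaces and uniform Roe algebras}
Morita equivalent uniform Roe algebras come from coarsely equivalent spaces \cite{BBFKVW}. For our spaces, the lattice of ideals is already enough.

\begin{theorem*}[See Corollary \ref{Cor.Orb} below]
Let $X$ and $Y$ be as in the lifting theorem. The following are equivalent.
\begin{enumerate}
\item $X$ and $Y$ are quasi-isometric.
\item $\Orb(\partial X)$ and $\Orb(\partial Y)$ are homeomorphic.
\item $\cstu(X)$ and $\cstu(Y)$ have isomorphic lattices of ideals.
\end{enumerate}
\end{theorem*}

\subsection{Paper organization}
The algebra $\mathcal P(\N)/\mathrm{Fin}$ may have wild automorphisms, while $\mathcal P(\N)$ has none, because it has atoms. If the points of a set can be joined to infinity by paths which move apart, then each path is an atom that the corona can see, and a homeomorphism must act on that set through an actual bijection. In an amenable space, most sets are too dense for this. We therefore give their points addresses which can be read off from sparser sets.

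Section \ref{Sec.Wide} contains the graph theory. Section \ref{Sec.Bumps} extracts discrete data from a homeomorphism, and Section \ref{Sec.Trivial} lifts these data. The quasi-isometry is built in Section \ref{Sec.QI}, and the applications are in Section \ref{Sec.App}.

\section{Wide spaces}\label{Sec.Wide}

Each space has a base point $o$, and we write $|x|=d(o,x)$ and $B(r)=B(o,r)$. We let $\Delta\geq2$ bound the degrees, and $V(r)\leq\Delta^{r+1}$ be the largest cardinality of an $r$-ball, in the spaces under discussion. A family of sets is \emph{$n$-separated} if its distinct members are at distance at least $n$. Points are treated as singletons. ``Almost all'' means all but finitely many, and $=^*$ is equality modulo finite sets.

\begin{definition}
A \emph{skeleton of scale $n$} consists of an $n$-separated family of finite connected sets, the \emph{clusters}, and an $n$-separated family of paths, the \emph{links}, each joining two clusters, such that
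\begin{enumerate}
\item the sizes of the clusters and links, and the distances from points to the nearest cluster, are uniformly bounded, and
\item the graph with the clusters as vertices and the links as edges has degrees at most $8$ and no finite component.
\end{enumerate}
A finite set is \emph{$(n,r)$-free} if its points are the starting points of an $n$-separated family of unbounded paths which avoid $B(r)$.
\end{definition}

\begin{definition}
A space is \emph{wide} if the following hold.
\begin{enumerate}
\item[(W1)] It has skeletons of all scales.
\item[(W2)] For each $n$ there is $L$ such that for each $r$ there is $r'$ with the following property: every finite $L$-separated set which lies on a geodesic and outside $B(r')$ is $(n,r)$-free.
\item[(W3)] For all $n,k,r$ there is $D$ such that every $D$-separated set of at most $k$ points outside $B(D)$ is $(n,r)$-free.
\end{enumerate}
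\end{definition}

\begin{theorem}\label{Thm.Wide}
A space satisfying $(I_d)$ for some $d>6$ is wide. A finitely generated group which is not virtually cyclic is quasi-isometric to a wide space.
\end{theorem}

\subsection{Skeletons}
The next lemma is a case of the matroid intersection theory of Aharoni and Berger \cite{AB}. We include a proof by the method of Haxell \cite{Hax}.

\begin{lemma}\label{Lem.Tree}
Consider a finite multigraph with a reflexive and symmetric relation of \emph{conflict} on its edges. Suppose that for every $p\geq1$, every partition of the vertices into $p+1$ classes, and every set of at most $2p$ edges, some edge joins two different classes and conflicts with no edge of that set. Then there is a spanning tree without conflicts between distinct edges.
\end{lemma}

\begin{proof}
Suppose not, and consider the conflict-free forests $I$ of maximal size. For edges $x_1,\dots,x_k$, let $Y_i$ be the set of edges of $I$ in conflict with $x_i$, and let $I_i=I\setminus\bigcup_{h<i}Y_h$. Call the sequence admissible if each $x_i$ joins two components of $I_i$ and conflicts with no edge in $\bigcup_{h<i}(Y_h\cup\{x_h\})$. Then the $x_i$ are distinct and the $Y_i$ are disjoint. Choose $I$ and an admissible sequence with $(|Y_1|,\dots,|Y_k|,\infty)$ lexicographically least.

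If no $Y_i$ is empty, then $I_{k+1}$ has $p+1$ components with $p>\sum_i|Y_i|$. The hypothesis then extends the sequence, against minimality. So some $Y_m$ is empty, and $I\cup\{x_m\}$ is conflict-free and contains a cycle. This cycle contains an edge $y\in Y_i$ for some $i<m$; take $i$ least. Replace $y$ by $x_m$ in $I$. This does not change the components of $I_1,\dots,I_i$, nor the sets $Y_1,\dots,Y_{i-1}$, and it removes $y$ from $Y_i$. So $x_1,\dots,x_i$ contradicts minimality.
\end{proof}

\begin{lemma}\label{Lem.Skeleton}
A space satisfying $(I_d)$ for some $d>3$ satisfies \emph{(W1)}.
\end{lemma}

\begin{proof}
Fix $n$ and $a\in(2/d,1-1/d)$. Let $M$ be large and $r=\lfloor M^a\rfloor$. Unnamed positive constants $c_i$ do not depend on $M$. As clusters, take a maximal $n$-separated family of connected sets with $M$ points. Balls of radius $k$ have at least $c_1k^d$ points, so every point is within $R=c_2M^{1/d}+n$ of a cluster.

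For each $x$ fix a geodesic from $x$ to a nearest cluster, its \emph{access path}. The set of points at distance more than $n$ from the clusters has components with fewer than $M$ points. If the access path of $x$ contains $u$, then $x$, or the component of $x$, meets $B(u,n+1)$. So each vertex lies on at most $V(n+1)M$ access paths.

Give each cluster $8$ ports. A \emph{candidate} is a path of length at most $r$ between two clusters, with a port chosen at each end. Two candidates conflict if they share a port or are at distance less than $n$. Fix finitely many clusters and identify all others to one vertex $\infty$. We verify the hypothesis of Lemma \ref{Lem.Tree}.

Let the classes not containing $\infty$ be numbered $1,\dots,p$, and fix at most $2p$ candidates. The $n$-neighborhood $U$ of their paths has $|U|\leq4prV(n)$, and they exhaust the ports of at most $p/2$ clusters. Call the other clusters available. Suppose that no path of length at most $r$ avoids $U$ and joins available clusters of different classes.

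Let $D_i^k$ be the set of points which can be reached from an available cluster of class $i$ by a path of length at most $k$ avoiding $U$. For $q=\lfloor r/2\rfloor$, the sets $D_1^q,\dots,D_p^q$ are disjoint. Let $u_i$ count the points of $U$ which lie in a cluster of class $i$ or are adjacent to $D_i^q$. Since $\sum_iu_i\leq(\Delta+1)|U|$, at least $p/4$ classes have an available cluster and satisfy $u_i\leq16(\Delta+1)rV(n)$. For these, as $a<1-1/d$, we get $|D_i^0|\geq M/2$ and
\[|D_i^{k+1}|-|D_i^k|\geq c|D_i^k|^{1-1/d}-u_i\geq\tfrac c2|D_i^k|^{1-1/d}\qquad(k<q).\]
As $R\leq q/2$, this gives $|D_i^q\setminus D_i^R|\geq c_3r^d$.

The access path of a point $x\in D_i^q\setminus D_i^R$ meets $U$ or ends in an unavailable cluster. Otherwise it would show either that $x\in D_i^R$ or that a forbidden path exists. Therefore
\[\tfrac p4c_3r^d\leq\big(4prV(n)+pM/2\big)V(n+1)M,\]
which is false for large $M$ since $ad>2$.

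So each finite set of clusters can be joined to its complement by conflict-free candidates. A pointwise limit of these choices gives the links.
\end{proof}

\subsection{Escaping paths}

\begin{lemma}\label{Lem.Random}
Suppose that there are $\beta>2$, $C>0$, and for each $x$ a random path $\omega_x$ from $x$, moving by at most one edge per unit of time, such that
\[\mathbb P\big(\omega_x(t)=v\text{ for some }t\geq T\big)\leq CT^{-\beta}\]
for all $v$ and $T\geq1$. Then \emph{(W2)} and \emph{(W3)} hold.
\end{lemma}

\begin{proof}
Take the paths independent; they are almost surely unbounded. Suppose that $d(x,y)\geq2n$ and $d(\omega_x(t),\omega_y(t'))<n$. Then $\max\{t,t'\}\geq d(x,y)/4$. By conditioning on the path with the smaller time, the probability that this happens with $\max\{t,t'\}\in[T,2T)$ is at most $4TV(n)\cdot CT^{-\beta}$. Summing over dyadic $T$,
\[\mathbb P\big(d(\omega_x,\omega_y)<n\big)\leq C'V(n)\,d(x,y)^{1-\beta}.\]
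Also, $\omega_x$ meets $B(r)$ with probability at most $CV(r)(|x|-r)^{-\beta}$.

For a set as in (W2) or (W3), with $L,r',D$ large, the probabilities of the bad events involving any given path therefore sum to at most $1/8$. Each event involves at most two paths. By the asymmetric Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}, with positive probability none occurs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm.Wide}]
Under $(I_d)$, the transition probabilities of the simple random walk are at most $Ct^{-d/2}$ \cite{Var}. So Lemma \ref{Lem.Random} applies with $\beta=d/2-1$, and Lemma \ref{Lem.Skeleton} gives (W1).

Let $G$ be a group as in the statement. By Gromov's theorem \cite{Gro,DW} and the growth formula for nilpotent groups, either $V(r)\geq cr^4$, or $G$ is quasi-isometric to $\Z^2$ or $\Z^3$. In the first case $(I_4)$ holds \cite{CS}, and so does (W1). Let $g_j$ be independent and uniform in $B(2^j)$. During its $j$th stage, which lasts $2^j$ steps, let $\omega_x$ follow the translate of a fixed geodesic from the identity to $g_j$, waiting at the end if necessary. For $j\geq1$, this stage starts at any given point with probability at most $1/V(2^{j-1})$. So it visits any given point with probability at most $(2^j+1)/V(2^{j-1})$, and Lemma \ref{Lem.Random} applies with $\beta=3$.

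In $\Z^m$, $m\geq2$, take the clusters $z+\{0,\dots,n\}e_1$ and the links $z+\{n,\dots,2n\}e_1$ for $z\in(2n\Z)^m$. To show that a set is free it suffices to find an integer vector $v$ of controlled length such that the lines $x+\R v$ through its points are far apart. Indeed, we can then follow a half of each line along which the norm does not decrease. For (W2), reflect the coordinates so that their sum increases along the geodesic, and take $v=e_1-e_2$. For (W3), fix $k^2$ pairwise nonparallel vectors. For large $D$, each pair of points rules out at most one of them.
\end{proof}

\section{Systems of bumps}\label{Sec.Bumps}

From now on, $X$ and $Y$ are spaces and $\alpha\colon C(\nu X)\to C(\nu Y)$ is a $^*$-isomorphism. We use the same letter for a Higson function and its class. The norm $\|\cdot\|$ is the supremum norm.

\begin{definition}
A \emph{bump} is a finitely supported function with values in $[0,1]$ and maximum $1$, all of whose superlevel sets are connected. A \emph{peak} is a point where it equals $1$. A \emph{system} is a family $(f_t)_{t\in T}$ of bumps with disjoint supports and $\Lip(f_t)\to0$. For $S\subseteq T$, we consider the Higson function $f_S=\sum_{t\in S}f_t$, and we write $f=f_T$.
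\end{definition}

\subsection{Transporting systems}
A \emph{summand} of a positive element $g$ of the corona algebra is an element $u$ with $0\leq u\leq g$ and $u(g-u)=0$. Choose lifts with $0\leq u\leq g$, fix $\eps>0$, and let $E_u=\{g>\eps\}\cap\{u>\eps/2\}$. At infinity, $g-u\to0$ on $E_u$ and $u\to0$ on $\{g>\eps\}\setminus E_u$. As $u$ is Higson,
\begin{equation}\label{Eq.Cut}
\text{only finitely many edges join $E_u$ to $\{g>\eps\}\setminus E_u$.}
\end{equation}
If $g=f$ comes from a system, then almost all of the connected sets $\{f_t>\eps\}$ are contained in $E_u$ or disjoint from it. The alternative is read off at a peak, so it does not depend on $\eps$. Hence the summands of $f$ are exactly the $f_S$, and they form a copy of $\mathcal P(T)/\mathrm{Fin}$. Likewise, for $0<s<1$ the summands of $(f-s)_+$ are the $(f_S-s)_+$.

\begin{proposition}\label{Prop.Transport}
For each system $(f_t)_{t\in T}$ on $X$ there is a system $(f'_t)_{t\in T'}$ on $Y$ with $\alpha(f)=f'$. Consequently, there is an isomorphism $S\mapsto S'$ from $\mathcal P(T)/\mathrm{Fin}$ onto $\mathcal P(T')/\mathrm{Fin}$ with $\alpha(f_S)=f'_{S'}$.
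\end{proposition}

\begin{proof}
Let $g\colon Y\to[0,1]$ lift $\alpha(f)$. For $0<s<1$, an \emph{$s$-component} is a component of $\{g>s\}$, and its \emph{height} is the supremum of $g$ on it. Restricting $(g-s)_+$ to a union of $s$-components gives a summand of $(g-s)_+$. By the above, this summand equals $(u-s)_+$ for a summand $u$ of $g$. If it is nonzero, then it has norm $1-s$ in the corona and uncountably many summands of its own. We draw three conclusions.

(a) \emph{All $s$-components are finite.} Let $C$ be an $\eps$-component with $\eps<s$. By \eqref{Eq.Cut}, each summand of $(g-\eps)_+1_C$ is determined by a subset of $C$ with finite edge boundary in $C$. There are only countably many of these. So $(g-\eps)_+1_C\in c_0(Y)$, and $C\cap\{g>s\}$ is finite.

(b) \emph{The heights of the $s$-components accumulate only at $s$ and $1$.} Otherwise some summand has norm strictly between $0$ and $1-s$.

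(c) \emph{For $\eps<s<s_1$, only finitely many $\eps$-components contain two $s$-components of height at least $s_1$.} Otherwise, select one of the two in each of infinitely many $\eps$-components, and let $(u-s)_+$ be the resulting summand. By \eqref{Eq.Cut}, $u$ is asymptotic to $g$ on the whole of these $\eps$-components. So $(u-s)_+$ does not tend to zero on the unselected $s$-components, a contradiction.

Let $T'$ be the set of $\frac12$-components of height at least $\frac34$, and let $y_t\in t$ maximize $g$ on $t$. By (b), $g(y_t)\to1$. By (a) and (c), there are $\eps_t\in(0,\frac12]$ tending to zero such that the $\eps_t$-component of $y_t$ contains no other $y_u$. These components are then disjoint. Let $\beta_t(y)$ be the supremum of those $s$ for which $y$ lies in the $s$-component of $y_t$, or $0$ if there are none, and put
\[f'_t=\frac{(\beta_t-\eps_t)_+}{g(y_t)-\eps_t}.\]
We have $\beta_t\leq g$, and $\beta_t(z)\geq\min\{\beta_t(y),g(z)\}$ for adjacent $y,z$. So $\beta_t$ varies along each edge by no more than $g$ does. Thus $(f'_t)$ is a system, and $f'\leq g+o(1)$.

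Conversely, let $y_k\to\infty$ and $\lim_kg(y_k)>s>0$. By (a) and (b), the $s$-components of the $y_k$ go to infinity and their heights tend to $1$. For large $k$ they contain some $y_t$. This is clear if $s\leq\frac12$, and follows from (c) with $\eps=\frac12$ otherwise. Hence $\liminf_kf'(y_k)\geq s$, and $f'-g\in c_0(Y)$.
\end{proof}

\subsection{Transferable maps}

\begin{definition}
A \emph{sort} is a disjoint union $T$ of the index sets of finitely many systems on $X$. Proposition \ref{Prop.Transport} gives a set $T'$ and an isomorphism $S\mapsto S'$ modulo finite sets.
\begin{enumerate}
\item $T$ is \emph{trivial} if this isomorphism is induced by a bijection between cofinite subsets of $T$ and $T'$.
\item A finite-to-one partial map $\pi$ from a sort $T$ to a sort $U$ is \emph{transferable} if there is a finite-to-one partial map $\pi'$ from $T'$ to $U'$ with $(\pi^{-1}S)'=^*\pi'^{-1}(S')$ for all $S\subseteq U$.
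\end{enumerate}
\end{definition}

The map $\pi'$ is unique modulo a finite set. Restrictions, compositions, and finite disjoint unions of transferable maps are transferable. If $\pi$ is injective, then every subset of the domain of $\pi'$ is almost a preimage. So $\pi'$ is injective on a cofinite set, and $\pi^{-1}$ is transferable. A sort with a transferable injection into a trivial sort is trivial.

\begin{lemma}\label{Lem.Contain}
Let $(f_t)_{t\in T}$ and $(g_u)_{u\in U}$ be systems. If $\pi\colon T\to U$ is finite-to-one and $\|f_t(1-g_{\pi(t)})\|\to0$, then $\pi$ is transferable.
\end{lemma}

\begin{proof}
In the corona $fg_S=f_{\pi^{-1}S}$, so $f'g'_{S'}=f'_{(\pi^{-1}S)'}$. Evaluate this at a chosen peak of each $f'_t$. Taking $S=U$, we see that almost all these peaks lie in the support of some $g'_u$. We may let $\pi'(t)=u$.
\end{proof}

A family of disjoint finite connected sets is \emph{separated} if, for each $n$, only finitely many pairs of its members are within distance $n$. It gives a system of \emph{tents} $(1-d(\cdot,P)/r_P)_+$, for any radii $r_P\to\infty$ small enough to make the supports disjoint. Comparing two choices of radii with a much smaller third one, Lemma \ref{Lem.Contain} shows that the identity map between them is transferable. So we regard separated families as sorts. The lemma also gives our source of transferable maps:
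\begin{equation}\label{Eq.Contain}
\parbox{.82\textwidth}{if each member of a separated family is contained in a member of a second one, then the map sending it to that member is transferable.}
\end{equation}

Finitely many transferable maps on a sort $T$ define a locally finite graph with edges $\{t,\pi(t)\}$, and the maps $\pi'$ define one on $T'$. Call a set \emph{almost invariant} if only finitely many edges leave it. This property is preserved by $S\mapsto S'$ and by its inverse.

\begin{lemma}\label{Lem.Columns}
Let $\sigma\colon T\to T$ be a transferable injection and $S=T\setminus\sigma(T)$. Suppose that $T$ is the union of the forward orbits $O_x$, $x\in S$. Then $S$ is trivial.
\end{lemma}

\begin{proof}
After a finite modification, $\sigma'$ is injective and its range misses $S'$. For almost all $y\in S'$ the forward orbit $O_y$ is infinite. These orbits are disjoint and invariant. Each corresponds to an infinite almost invariant subset of $T$, which must almost contain some $O_x$. Then $(O_x)'$ is an infinite almost invariant subset of $O_y$, so $(O_x)'=^*O_y$. Put $\chi(y)=x$. The map $\chi$ is injective.

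Let $E\subseteq S$ and $O_E=\bigcup_{x\in E}O_x$. The set $(O_E)'$ is almost invariant, so for almost all $y$ it contains $O_y$ or is disjoint from it. It almost contains $O_y$ if $\chi(y)\in E$, and is almost disjoint from $O_y$ otherwise. As $E=O_E\cap S$, we get $E'=^*\chi^{-1}(E)$. Taking $E=S\setminus\chi(S')$ shows that $\chi$ has cofinite range.
\end{proof}

\begin{lemma}\label{Lem.Index}
Let $T=\bigsqcup_{j\in\N}T_j$ be a sort with each $T_j$ finite. Suppose that finitely many transferable maps preserve each $T_j$, and that every component of their graph meets a trivial set $W\subseteq T$. Then there is a partition $T'=\bigsqcup_jT'_j$ into finite sets with
\[\Big(\bigcup_{j\in E}T_j\Big)'=^*\bigcup_{j\in E}T'_j\ \text{ for all }\ E\subseteq\N.\]
\end{lemma}

\begin{proof}
An infinite almost invariant subset of $T$ contains infinitely many components. So it has uncountably many almost invariant subsets, even modulo finite sets, and it has infinite intersection with $W$. It follows that all components of $T'$ are finite and almost all of them meet $W'$. Transfer the index $j$ to $W'$ by the bijection, and give each component the index of one of its points in $W'$. Modulo finite sets, both sides of the formula are unions of components, and they agree on $W'$.
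\end{proof}

\section{Every system is trivial}\label{Sec.Trivial}

Throughout this section, $X$ is wide. Our goal is the following.

\begin{theorem}\label{Thm.Trivial}
The index set of every system on $X$ is trivial.
\end{theorem}

\subsection{Addresses}\label{Sub.Address}
We begin with a finite construction. Fix $h,L\in\N$ and a prefix-free binary code for pairs of natural numbers, in which $(\ell,v)$ has length $O(\log(2+\ell+v))$. Let $\lambda_\ell=10^\ell\lambda_0$, and let $N_\ell$ be the least power of $2$ with $N_\ell\geq(2V(10\lambda_\ell)+1)^2$. Let $b_\ell=O(\log\lambda_\ell)$ bound the code lengths of the pairs $(\ell,v)$ with $v\leq\lambda_\ell^2$. Choose $\lambda_0\geq\max\{h,L\}$ so large that
\begin{equation}\label{Eq.Lambda}
2^{\lambda_\ell^2}>4N_{\ell+1}\ \text{ for all }\ell,\qquad\text{and}\qquad\sum_\ell\frac{b_\ell}{\lambda_\ell}\leq\frac1{2L}.
\end{equation}

Let $P_1,\dots,P_k$ be disjoint sequences of $N_m$ distinct points each, where $m\geq1$ and $k\leq\lambda_m$. Assume that consecutive terms are within distance $h$. For $\ell\leq m$, cut each sequence into consecutive \emph{blocks of level $\ell$}, of length $N_\ell$.

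\begin{lemma}\label{Lem.Anchors}
One can choose in each block of each level $\ell$ a point $a$, its \emph{anchor}, and a geodesic $\gamma_a$ from a point $e_a$ to $a$, as follows.
\begin{enumerate}
\item The anchor $a$ is at distance more than $10\lambda_\ell$ from $o$, from the other anchors of level at least $\ell$, and from the points $e_b$ with $b$ of higher level.
\item If the union of the geodesics of higher level is within $2\lambda_\ell$ of $a$, then $e_a$ is a nearest point of that union, and we call $a$ \emph{attached}. Otherwise $\gamma_a$ has length $\lambda_\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use downward induction on $\ell$. The conditions imply that
\begin{equation}\label{Eq.Apart}
d(\{a,e_a\},\{b,e_b\})>6\lambda_i\quad\text{and}\quad d(\{a,e_a\},o)>6\lambda_i
\end{equation}
for distinct anchors $a,b$ of level at least $i$. Call a point forbidden if it is within $10\lambda_\ell$ of $o$, or of $\{b,e_b\}$ for an anchor $b$ of higher level. Put $v=V(10\lambda_\ell)$. By \eqref{Eq.Apart} with $i=\ell+1$, and since $h\leq\lambda_\ell$, a run of consecutive forbidden terms stays near $o$ or near a single pair $\{b,e_b\}$. So it has at most $2v$ terms, and each block has more than $2v$ allowed points.

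Regard each allowed point as an edge from its block to an extra vertex. Let two points conflict if they are within $10\lambda_\ell$. Each point conflicts with at most $v$ points, so Lemma \ref{Lem.Tree} selects the anchors.
\end{proof}

Parametrize $\gamma_a$ from $e_a$. Its \emph{body} is the part with parameter at least $L$. Its \emph{marks} are $\gamma_a(L),\gamma_a(2L),\dots$, and $\pos(\gamma_a(iL))=i$. By (2), each body is at distance at least $L$ from the geodesics of higher level. By (1), geodesics of the same level are far apart. So the bodies are $L$-separated.

The \emph{carrier} of an attached anchor $a$ is the geodesic of higher level which contains $e_a$. By \eqref{Eq.Apart}, $e_a$ is far from the ends of that geodesic. The carrier of any other anchor $a$ is $\gamma_a$. In both cases, let $\mu(a)$ be a mark of the carrier within $L$ of $e_a$. The map $\mu$ is injective.

For $\ell<m$, give the $i$th anchor of level $\ell$ in a sequence the \emph{label} $(\ell,\min\{v_2(i),\lambda_\ell^2\})$, where $v_2$ is the $2$-adic valuation. Give the anchor of level $m$ in $P_i$ the label $(m,i)$. By \eqref{Eq.Apart}, a carrier of length $l$ carries at most $l/\lambda_\ell$ anchors of level $\ell$. By \eqref{Eq.Lambda}, it has enough marks for us to write on them, one bit per mark, the codes of the labels of all anchors that it carries. We write these in the order of $\pos\circ\mu$ and pad with zeros.

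We keep the following structure: the terms of the $P_i$ with their successor map $\sigma$, the marks of the carriers with their successor map $\tau$, the map $\mu$, and the set of marks bearing the bit $1$.

\begin{lemma}\label{Lem.Address}
The anchors of level $0$ have pairwise distinct numerical \emph{addresses}. These are defined from the structure above, the function $\pos$, and the parameters $\lambda_0$ and $m$ by a fixed formula, which uses only arithmetic and quantifiers over points, sets of points, and numbers.
\end{lemma}

\begin{proof}
With set quantifiers we can say that one point precedes another on a $\sigma$-path or a $\tau$-path. So for an anchor $a$ we can define two finite sets of numbers: the positions on its carrier which bear a $1$, and the positions on its carrier which lie in the range of $\mu$. Together with $\pos(\mu(a))$, they determine the label of $a$.

For a term $x$, let $i_\ell(x)$ count the anchors of level $\ell$ in its sequence up to and including $x$. Let $\ell<m$ and $v<\lambda_\ell^2$. The $v$th binary digit of $i_\ell(x)$ is $1$ exactly when the last anchor up to $x$ with a label $(\ell,w)$, $w\geq v$, exists and has $w=v$. Let the address of $x$ encode all these digits, together with the label of the anchor of level $m$ in its sequence.

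Suppose that $x$ and $y$ have the same address, so that they lie in the same sequence. If $\ell+1=m$ or $i_{\ell+1}(x)=i_{\ell+1}(y)$, then they are at most $2N_{\ell+1}$ terms apart. Since $i_\ell(x)\equiv i_\ell(y)$ modulo $2^{\lambda_\ell^2}$, \eqref{Eq.Lambda} gives $i_\ell(x)=i_\ell(y)$. By downward induction, $i_0(x)=i_0(y)$. For anchors of level $0$ this means $x=y$.
\end{proof}

\subsection{A decomposition into annuli}
For each $n$, fix a skeleton of scale $n$ and a point in each of its clusters. Partition these points into infinite sequences, called \emph{threads}, in which consecutive terms are at most three links apart.

To see that this is possible, take a rooted spanning tree of each component. Let each vertex with infinitely many descendants choose a child with the same property. This splits the tree into rays with finite trees attached. A finite rooted tree can be enumerated in steps of length at most $3$, starting at the root and ending at the root or one of its children \cite{Sek}. Concatenate these enumerations along each ray.

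Let $h(n)$ bound the distance between consecutive terms, and let $L(n)\geq n$ be as in (W2). These determine the constants of Section \ref{Sub.Address}. Let $\kappa(n)$ be $h(n)N_0$ plus the largest distance from a point to the threads.

Given radii $r_{j-2}<\dots<r_{j+1}$ and $n\leq j$, we build the \emph{$(j,n)$-configuration}. Take the finitely many threads which meet $\{r_j/2\leq|x|\leq2r_{j+1}\}$, and start each at its first term in this set. By (W3), choose a \emph{root} on each so that the set of roots is $(n,r_{j-2})$-free. Cut these threads to a common length $N_m$, with $m$ so large that Section \ref{Sub.Address} applies and we retain the roots and all terms in the set above. The configuration consists of these sequences, the clusters and links within three steps of them, the geodesics $\gamma_a$, and the balls $B(e_a,L)$.

Let $k_j=j|B(r_{j-1})|$, and let $D_j\geq j$ be given by (W3) for $(j,k_j,r_{j-2})$. Choose the radii recursively, with $r_{j+1}\geq10r_j$, so that for all $j\geq3$ and $n\leq j$:
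\begin{enumerate}
\item[(R1)] $r_{j+1}>r_j+k_jD_j$ and $r_j\geq2\kappa(n)$;
\item[(R2)] after a term outside $B(r_j/3)$, a thread of scale $n$, with the clusters and links within three steps of it, avoids $B(r_{j-1})$;
\item[(R3)] $r_{j-1}/2$ exceeds the radius $r'$ given by (W2) for $n$ and $r_{j-2}$;
\item[(R4)] the $(j,n)$-configuration lies in $B(r_{j+2})$.
\end{enumerate}
Each condition is a lower bound on one radius in terms of the earlier ones. For (R2), note that only finitely many terms of threads lie in a given ball. By (R2) and Lemma \ref{Lem.Anchors}(1), the configuration avoids $B(r_{j-1}/2)$. Each point of the annulus $X_j=\{r_j\leq|x|<r_{j+1}\}$ is within $\kappa(n)$ of an anchor of level $0$.

Suppose that $n_j\to\infty$ and that, for each $j$, we have an $n_j$-separated family of connected subsets of $B(r_{j+5})\setminus B(r_{j-5})$. Splitting according to $j$ modulo $11$ gives finitely many separated families. So the disjoint union over $j$ is a sort, and \eqref{Eq.Contain} applies to such sorts.

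\begin{lemma}\label{Lem.Free}
If $n_j\to\infty$ and each $S_j\subseteq B(r_{j+2})$ is $(n_j,r_{j-2})$-free, then the sort $\bigsqcup_jS_j$ is trivial.
\end{lemma}

\begin{proof}
We may assume that $S_j$ is empty for small $j$. We define sets $Q_j\subseteq X_j$ recursively, with one point for each element of $\bigsqcup_{i\leq j-3}S_i$, so that $|Q_j|\leq k_j$. Take paths which witness that $S_{j-3}$ is free, and paths which witness that $Q_{j-1}$ is $(j-1,r_{j-3})$-free. Assign to these paths distinct radii $r_j+iD_j$ with $1\leq i\leq k_j$, and stop each path when it first reaches its radius. Let $Q_j$ be the set of endpoints. It is $D_j$-separated and lies outside $B(D_j)$, so it is $(j,r_{j-2})$-free and the recursion continues.

The stopped paths of each of the two kinds form a sort. By \eqref{Eq.Contain}, the map sending the start of a path to its end is transferable. Now apply Lemma \ref{Lem.Columns} to $\bigsqcup_jS_j\sqcup\bigsqcup_jQ_j$.
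\end{proof}

\subsection{Reading the addresses}

\begin{proof}[Proof of Theorem \ref{Thm.Trivial}]
Choose one peak of each bump. These points form a separated set $A$. By Lemma \ref{Lem.Contain}, it suffices to show that $A$ is trivial. Choose $n_j\leq j$ tending to infinity so slowly that the balls $B(x,\kappa(n_j))$, for $x\in A\cap X_j$ and $j$ large, form a separated family.

Let $T_j$ be the structure of Lemma \ref{Lem.Address} for the $(j,n_j)$-configuration, and let $T=\bigsqcup_jT_j$. Send each $x\in A\cap X_j$ to an anchor of level $0$ in $T_j$ which lies in its ball. By \eqref{Eq.Contain}, this is a transferable injection. So it suffices to show that the anchors of level $0$ form a trivial subset of $T$.

\begin{claim}
The maps $\sigma$, $\tau$, and $\mu$ are transferable.
\end{claim}

\begin{proof}
Split the links into $15$ classes so that no cluster is an end of two links of the same class. Crossing a link of a given class in a given direction is a composition of injective maps as in \eqref{Eq.Contain} and their inverses: pass from the cluster to the end of the link, to the link, to its other end, and to the next cluster. The map $\sigma$ is a finite union of restrictions of compositions of at most three such crossings.

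For $\tau$, use the segments between consecutive marks. Those which start at positions of a given parity are $L$-separated.

For $\mu$, the balls $B(e_a,L)$ are $L$-separated by \eqref{Eq.Apart}. If $\gamma_a$ has length less than $L$, this ball contains $a$. Otherwise, pass from $a$ to the body of $\gamma_a$, to its first mark, and to the ball. Finally, pass from the ball to $\mu(a)$.
\end{proof}

Every component of the graph of $\sigma,\tau,\mu$ contains a root, and the roots form a trivial set by Lemma \ref{Lem.Free}. So Lemma \ref{Lem.Index} gives a partition $T'=\bigsqcup_jT'_j$. The maps $\sigma',\tau',\mu'$ preserve almost all $T'_j$.

Let $\xi$ be a nonprincipal ultrafilter on $\N$. The map $S\mapsto S'$ descends to an isomorphism $\prod_\xi\mathcal P(T_j)\to\prod_\xi\mathcal P(T'_j)$. On atoms, it gives a bijection
\[\Theta_\xi\colon\prod\nolimits_\xi T_j\to\prod\nolimits_\xi T'_j.\]
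This bijection matches the internal subsets, and intertwines $\sigma,\tau,\mu$ with $\sigma',\tau',\mu'$. On the marks of $T'$, let $\pos'$ be one plus the number of iterated $\tau'$-predecessors.

\begin{claim}
$\pos'\circ\Theta_\xi=\pos$, as functions with values in $\prod_\xi\N$.
\end{claim}

\begin{proof}
Choose a mark $x_j\in T_j$ for each $j$, and let $S_j$ be the set of marks on the same carrier. By (W2), (R3), and Lemma \ref{Lem.Free}, $S=\bigsqcup_jS_j$ is trivial. Let $\varphi$ be the corresponding bijection; it induces $\Theta_\xi$ on $\prod_\xi S_j$. Modulo finite sets, $\varphi$ preserves the index $j$ and conjugates $\tau$ to $\tau'$, and $S'$ is invariant. So for almost all $j$, $\varphi$ maps the $\tau$-path $S_j$ in order onto an entire $\tau'$-path. Hence $\pos'(\varphi(x_j))=\pos(x_j)$.
\end{proof}

Thus $\Theta_\xi$, together with the identity of $\prod_\xi\N$, preserves everything that occurs in the formula of Lemma \ref{Lem.Address}. Define addresses in $T'_j$ by the same formula, with the same numerical parameters. By \L o\'s's theorem, $\Theta_\xi$ preserves addresses.

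This holds for every $\xi$. So for almost all $j$ there is a unique bijection preserving addresses between the anchors of level $0$ in $T_j$ and their counterparts in $T'_j$. These bijections induce every $\Theta_\xi$, and therefore they induce $S\mapsto S'$ on the anchors of level $0$.
\end{proof}

\section{From bumps to quasi-isometries}\label{Sec.QI}

We still assume that $X$ is wide. By Theorem \ref{Thm.Trivial}, after discarding finitely many bumps we can index a system and its image by the same set, so that $\alpha(f_S)=f'_S$. By Proposition \ref{Prop.Transport} applied to $\alpha^{-1}$, every system on $Y$ arises in this way. The \emph{core} of a bump $b$ is the connected set $\{b\geq3/4\}$.

\subsection{Matching points}

\begin{lemma}\label{Lem.Size}
Let $(f_t)$ and $(g_s)$ be systems on $X$. The following statements hold, as do those obtained by exchanging $X$ and $Y$.
\begin{enumerate}
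\item $\|f_tu\|-\|f'_t\alpha(u)\|\to0$ for each Higson function $u$.
\item $\|f_{t_k}g_{s_k}\|-\|f'_{t_k}g'_{s_k}\|\to0$ whenever $t_k,s_k\to\infty$.
\item If $R_t\in\N$ and $R_t\to\infty$, then $\diam\core(f'_t)\leq R_t|\supp f_t|$ for almost all $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the two terms have the same upper limit along every infinite set $S$, namely the corona norm of $f_Su$. For (2), pass to a subsequence along which bumps with different $k$ have disjoint supports on both sides, and apply (1) with $u=\sum_kg_{s_k}$.

Suppose that (3) fails for infinitely many $t$. For these $t$, the core of $f'_t$ contains an $R_t$-separated set of $|\supp f_t|+1$ points. After passing to a subsequence, tents of slowly growing radii at all these points form a system on $Y$. By (2), for large $t$ the corresponding $|\supp f_t|+1$ bumps on $X$ all meet $\supp f_t$. This is impossible, as their supports are disjoint.
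\end{proof}

The \emph{plateau} $p(x,R)=\min\{1,(2-d(\cdot,x)/R)_+\}$ equals $1$ on $B(x,R)$ and is supported in $B(x,2R)$. Put $F(R)=RV(2R)$. By (3), the bumps corresponding to a system of plateaus of radii $R_k$ eventually have cores of diameter at most $F(R_k)$.

\begin{definition}
Let $x_k\in X$, $y_k\in Y$, and $R_k\in\N$, with $y_k\to\infty$, $R_k\to\infty$, and $|x_k|\geq3R_k$ eventually. We say that $x_k$ \emph{matches $y_k$ at scale $R_k$} if, for each Higson function $u$, we have $u(x_k)-\alpha(u)(y_k)\to0$ along every subsequence on which the oscillation of $u$ on $B(x_k,R_k)$ tends to zero.
\end{definition}

\begin{lemma}\label{Lem.Lift}
Let $\rho\colon X\to\N$ tend to infinity, with $\rho(x)\leq|x|/10$ for almost all $x$. There are a separated set $Z\subseteq X$ and a finite-to-one map $z\colon X\to Z$ with $d(x,z(x))\leq\rho(x)$. There is also a map $\varphi\colon X\to Y$ such that $x_k$ matches $\varphi(x_k)$ at scale $2\rho(x_k)$ whenever $x_k\to\infty$.
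\end{lemma}

\begin{proof}
Take $Z$ maximal such that $d(w,w')>\min\{\rho(w),\rho(w')\}$ for distinct $w,w'\in Z$. Choose $z(x)\in Z$ within $\min\{\rho(x),\rho(z(x))\}$ of $x$. Take a system of tents $(f_w)_{w\in Z}$ in which the radius of $f_{z(x)}$ is at most $\rho(x)$ for every $x$. Let $\varphi(x)$ be a peak of $f'_{z(x)}$. To check matching, pass to a subsequence with $u(x_k)\to c$, and apply Lemma \ref{Lem.Size}(1) to $u-c$.
\end{proof}

\begin{lemma}\label{Lem.Match}
Suppose that $x_k$ matches $y_k$ at scale $R_k$.
\begin{enumerate}
\item If $(f_k)$ is a system with $f_k=1$ on $B(x_k,R_k)$, then $f'_k(y_k)\to1$.
\item If $x_k$ also matches $\tilde y_k$ at scale $R_k$, then eventually $d(y_k,\tilde y_k)\leq F(R_k)$.
\end{enumerate}
Suppose in addition that $R_k\leq R'_k\leq|y_k|/3$ and $\tilde y_k\in B(y_k,R'_k)$.
\begin{enumerate}\setcounter{enumi}{2}
\item If $\tilde x_k$ matches $\tilde y_k$ at scale $R_k$, then eventually $d(x_k,\tilde x_k)\leq5F(R'_k)$.
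\item If $|x_k|\geq10F(R'_k)$, then along a subsequence there are points $\tilde x_k$ within $5F(R'_k)$ of $x_k$ which match $\tilde y_k$ at scale $R_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For each $S\subseteq\N$ we have $f'_S(y_k)-1_S(k)\to0$. So $f'_{m(k)}(y_k)\to1$ for some $m(k)\to\infty$. If $m(k)\neq k$ infinitely often, there is an infinite $S$ with $m(S)\cap S=\emptyset$, a contradiction.

In the remaining items we may pass to subsequences, so that each sequence of bumps below is a system. Let $f_k=p(x_k,R_k)$.

(2) By (1), both points eventually lie in the core of $f'_k$.

(3) Let $g'_k=p(y_k,R'_k)$, with corresponding bumps $g_k$ on $X$. By (1), $\|f'_kg'_k\|\to1$. By Lemma \ref{Lem.Size}(2), the core of $g_k$ eventually meets $B(x_k,2R_k)$. In the same way it meets $B(\tilde x_k,2R_k)$, and its diameter is at most $F(R'_k)$.

(4) Let $h'_k$ be tents at $\tilde y_k$ whose radii grow so slowly that $\diam\core(h_k)\leq R_k$ eventually, by Lemma \ref{Lem.Size}(3). Let $\tilde x_k$ be a peak of $h_k$. As $\|h'_kg'_k\|=1$, the cores of $h_k$ and $g_k$ eventually meet, and so $d(x_k,\tilde x_k)\leq F(R'_k)+3R_k$. Matching follows from Lemma \ref{Lem.Size}(1), applied to the system $(4h_k-3)_+$.
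\end{proof}

\subsection{The lifting theorem}
The maps in Lemma \ref{Lem.Lift} behave like quasi-isometries whose constants grow as slowly as we wish. A diagonal argument now makes the constants bounded.

\begin{theorem}\label{Thm.Main}
Let $X$ be quasi-isometric to a wide space, $Y$ be a space, and $\alpha\colon C(\nu X)\to C(\nu Y)$ be a $^*$-isomorphism. For each separable $\mathcal A\subseteq C(\nu X)$ there is a quasi-isometry $\psi\colon X\to Y$ with $\alpha(u)\circ\psi=u$ for all $u\in\mathcal A$.
\end{theorem}

\begin{proof}
We may assume that $X$ is wide. Let $(u_i)$ be dense in $\mathcal A$, and fix lifts of all $u_i$ and $\alpha(u_i)$. Choose $\rho$ as in Lemma \ref{Lem.Lift}, growing so slowly that for each $i$ the following tend to zero as $x\to\infty$:
\begin{itemize}
\item the oscillation of $u_i$ on $B(x,2\rho(x))$;
\item the supremum of the oscillations of $\alpha(u_i)$ on the balls $B(y,\rho(x)^2)$ with $|y|\geq|x|^{1/2}$.
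\end{itemize}
Let $Z$ and $z$ be given by that lemma. Take a system of plateaus $(f_w)_{w\in Z}$ of radii at most $\rho(w)$, and put $\Omega(w)=\core(f'_w)$. By Lemma \ref{Lem.Size}(1),
\begin{equation}\label{Eq.Omega}
\sup_{y\in\Omega(w)}|\alpha(u_i)(y)-u_i(w)|\to0\quad\text{as }w\to\infty.
\end{equation}

Let $C_m=F(2m+1)$ and $K_m=5F(2C_m+1)$. Call $\psi\colon X\to Y$ \emph{$m$-good} on $A\subseteq X$ if, for all $x\in A$:
\begin{enumerate}
\item[(i)] $d(\psi(x),\psi(\tilde x))\leq C_m$ for each neighbor $\tilde x$ of $x$;
\item[(ii)] if $|\psi(x)|\geq K_m$, $\tilde x\in A$, and $d(\psi(x),\psi(\tilde x))\leq2C_m+1$, then $d(x,\tilde x)\leq K_m$;
\item[(iii)] if $|\psi(x)|\geq K_m$, then each point of $B(\psi(x),C_m+1)$ is within $C_m$ of $\psi(B(x,K_m))$;
\item[(iv)] if $x\in Z$, then $\psi(x)\in\Omega(x)$.
\end{enumerate}

\begin{claim}
There are $m$ and $r$ such that, for every $r'$, some map is $m$-good on $\{r\leq|x|\leq r'\}$.
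\end{claim}

\begin{proof}
Otherwise we can choose finite annuli $A_m$ on which no map is $m$-good, each as far out as we like. Arrange that their $K_m$-neighborhoods are disjoint and lie outside $B(100K_m)$, and that the plateaus $f_w$ with $w\in A_m$ have radius at least $2m$. Apply Lemma \ref{Lem.Lift} to a function which equals $m$ on the $m$th neighborhood, obtaining $\varphi$. One of (i)--(iv) fails for $\varphi$ at points $x_m\in A_m$, for infinitely many $m$. Note that $x_m$ matches $\varphi(x_m)$ at scale $2m$.

At scale $2m+1$, the point $x_m$ matches the image of any neighbor. So a failure of (i) contradicts Lemma \ref{Lem.Match}(2). Failures of (ii) and (iv) contradict items (3) and (1) of that lemma. Suppose that points $\tilde y_m$ violate (iii). Item (4) gives $\tilde x_m\in B(x_m,K_m)$ which match $\tilde y_m$ at scale $2m$. They also match $\varphi(\tilde x_m)$ at that scale. By item (2), eventually $d(\tilde y_m,\varphi(\tilde x_m))\leq C_m$, a contradiction.
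\end{proof}

Fix such $m$ and $r$, and write $C=C_m$ and $K=K_m$. For almost all $x$, a geodesic from $x$ to $z(x)$ avoids $B(r)$. So (i) and (iv) bound the values of the good maps at $x$ as $r'\to\infty$. A pointwise limit, extended arbitrarily to the remaining points, is a map $\psi$ which is $m$-good on a cofinite set. By (i), it is coarsely Lipschitz.

The map $\psi$ is finite-to-one. Indeed, by (ii) each point outside $B(K)$ has finite preimage. Suppose that $|\psi(x)|\leq K$ and $x$ is far out. Then $|\psi(z(x))|>K$ by (iv). So a geodesic from $x$ to $z(x)$ meets the finite set $\{\tilde x\colon K<|\psi(\tilde x)|\leq K+C\}$, which bounds $|x|$.

Let $Y_1=\{y\colon d(y,\psi(X))>C\}$. By (iii), only finitely many edges leave $Y_1$. If $Y_1$ is infinite, then $\alpha^{-1}(1_{Y_1})=1_{X_1}$ for an infinite set $X_1$ with finite boundary. This set contains the supports of infinitely many $f_w$. By Lemma \ref{Lem.Size}(1), $\Omega(w)\subseteq Y_1$ for almost all of those $w$, contradicting (iv). So $Y_1$ is finite.

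For almost all $y$, choose $\chi(y)$ with $d(\psi(\chi(y)),y)\leq C$. By (ii), $\chi$ is coarsely Lipschitz and $\chi\circ\psi$ is at bounded distance from the identity. So $\psi$ is a quasi-isometry.

In particular, for almost all $x$ we have
\[|\psi(x)|\geq|x|^{1/2}\quad\text{and}\quad d(\psi(x),\psi(z(x)))\leq\rho(x)^2.\]
By the choice of $\rho$, (iv), and \eqref{Eq.Omega}, the numbers $u_i(x)$, $u_i(z(x))$, $\alpha(u_i)(\psi(z(x)))$, and $\alpha(u_i)(\psi(x))$ differ by $o(1)$.
\end{proof}

\section{Homeomorphism groups, orbit spaces, and ideals}\label{Sec.App}

\subsection{When every homeomorphism is a quasi-isometry}
If two quasi-isometries are not at bounded distance, then a sum of tents separates their values along some sequence. So $\QI(X)\to\Homeo(\nu X)$ is always injective.

\begin{theorem}\label{Thm.Homeo}
Let $X$ be quasi-isometric to a wide space. Suppose that there is a separable $\mathcal A_0\subseteq C(\nu X)$ such that only the identity of $\QI(X)$ fixes $\mathcal A_0$ pointwise. Then, for every space $Y$, each homeomorphism $\nu X\to\nu Y$ is induced by a quasi-isometry. In particular, $\Homeo(\nu X)=\QI(X)$.
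\end{theorem}

\begin{proof}
Theorem \ref{Thm.Main} gives $\psi$ for $\mathcal A_0$, and $\psi_u$ for $\mathcal A_0\cup\{u\}$, where $u\in C(\nu X)$ is arbitrary. As $\psi^{-1}\psi_u$ fixes $\mathcal A_0$ pointwise, $\psi$ and $\psi_u$ are at bounded distance. Hence $\alpha(u)\circ\psi=u$.
\end{proof}

\begin{corollary}\label{Cor.Examples}
The conclusion of Theorem \ref{Thm.Homeo} holds for nonelementary hyperbolic groups, for irreducible symmetric spaces of noncompact type and rank at least $2$, and for finitely generated groups $G$ which are not virtually cyclic and have $\QI(G)$ countable.
\end{corollary}

\begin{proof}
Continuous functions on the Gromov compactification of a hyperbolic group are Higson; let $\mathcal A_0$ consist of their classes. A quasi-isometry which fixes the boundary pointwise moves the centers of ideal triangles by a bounded amount. For a nonelementary group, these centers are coarsely dense.

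A symmetric space as above is quasi-isometric to a cocompact lattice. Each of its quasi-isometries is at bounded distance from an isometry \cite{KL}, and the isometries act faithfully on the visual boundary. So the continuous functions on the visual compactification give $\mathcal A_0$.

If $\QI(G)$ is countable, choose for each nontrivial element a function that it moves.
\end{proof}

For the mapping class group of a closed surface of genus at least $3$, $\QI(G)$ is the extended mapping class group \cite{BKMM}. This gives the example in the introduction.

The next result, proved by a standard tree construction in the style of \cite{Rud}, shows that Theorem \ref{Thm.Main} is optimal.

\begin{proposition}\label{Prop.CH}
Under CH, $\nu\Z^2$ has $2^{\aleph_1}$ homeomorphisms. So they are not all induced by quasi-isometries.
\end{proposition}

\begin{proof}
We work in $\R^2$. Fix disjoint discs with centers $z_j$ and radii $R_j\to\infty$. For $t\in\prod_j[0,R_j/2]$, let $\psi_t$ be the identity off the discs, and on the $j$th disc let
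\[\psi_t(x)=x+t_j(1-|x-z_j|/R_j)e_1.\]
This is a bi-Lipschitz homeomorphism preserving each disc. On the $j$th disc, $\psi_t^{\pm1}$ and $\psi_s^{\pm1}$ differ by at most $2|t_j-s_j|$. Enumerate the corona algebra as $(u_\beta)_{\beta<\omega_1}$. For each $\beta$ there are $\rho^\beta_j\to\infty$ such that $u_\beta\circ\psi_t^{\pm1}=u_\beta\circ\psi_s^{\pm1}$ whenever $|t_j-s_j|\leq\rho_j^\beta$ eventually.

For $\sigma\in2^{<\omega_1}$, choose intervals $I_j^\sigma\subseteq[0,R_j/2]$ with lengths tending to infinity, such that eventually $I_j^\tau\subseteq I_j^\sigma$ when $\tau$ extends $\sigma$. If $\sigma$ has length $\beta$, we require $I_j^{\sigma0}$ and $I_j^{\sigma1}$ to have length at most $\rho_j^\beta$ and mutual distance tending to infinity. At limit stages we diagonalize.

Along a branch, take $t\in\prod_jI_j^\sigma$. Each $u\circ\psi_t^{\pm1}$ is then eventually constant, and the limits define mutually inverse automorphisms. Suppose that two branches split at $\sigma$. Take a Higson function which is eventually $1$ on $z_j+I_j^{\sigma0}e_1$ and $0$ on $z_j+I_j^{\sigma1}e_1$. Its two images differ along $(z_j)$.
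\end{proof}

\subsection{Orbit spaces and ideals}

\begin{corollary}\label{Cor.Orb}
Let $X$ be quasi-isometric to a wide space and $Y$ be a space. The following are equivalent.
\begin{enumerate}
\item $X$ and $Y$ are quasi-isometric.
\item $\Orb(\partial X)$ and $\Orb(\partial Y)$ are homeomorphic.
\item $\cstu(X)$ and $\cstu(Y)$ have isomorphic lattices of ideals.
\end{enumerate}
If $X$ is as in Theorem \ref{Thm.Homeo}, then also $\Homeo(\qOrb(\partial X))=\QI(X)$.
\end{corollary}

\begin{proof}
Coarse equivalences induce homeomorphisms of orbit spaces \cite[Section 2.4]{BBE} and Morita equivalences of uniform Roe algebras \cite{BNW}. So (1) implies (2) and (3). Since $C(\Orb(\partial X))\cong C(\nu X)$ \cite[Section 3.3]{BBE}, Theorem \ref{Thm.Main} shows that (2) implies (1).

Assume (3). The compact operators $\mathcal K$ form the least nonzero ideal, so the quotients by $\mathcal K$ have isomorphic lattices of ideals. These lattices are the topologies of their primitive ideal spaces. The bounded continuous functions on a topological space are determined by its lattice of open sets. By the Dauns--Hofmann theorem, the two quotients therefore have isomorphic centers. The centers are $C(\nu X)$ and $C(\nu Y)$ \cite[Proposition 3.6]{BBFVW}, and (1) follows.

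Finally, a homeomorphism $\Phi$ of $\qOrb(\partial X)$ induces one of $\nu X$. After composing with a quasi-isometry, we may assume that the latter is the identity. The compact open subsets of $\qOrb(\partial X)$ are the images $U_A$ of the sets $\overline A\cap\partial X$ for $A\subseteq X$, and the image of $U_A$ in $\nu X$ is the trace of the closure of $A$. Two infinite sets with the same trace are at finite Hausdorff distance, since otherwise a sum of tents distinguishes them. So $\Phi$ fixes each $U_A$. These sets form a basis of a $T_0$ space, and hence $\Phi$ is the identity.
\end{proof}

Our proof does not cover all spaces of isoperimetric dimension greater than $1$, and we have only a sufficient condition for every homeomorphism to lift. This leaves two problems.

\begin{problem}
Does Theorem \ref{Thm.Main} hold for every space $X$ satisfying $(I_d)$ for some $d>1$?
\end{problem}

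\begin{problem}
Suppose that a wide space $X$ has no subalgebra $\mathcal A_0$ as in Theorem \ref{Thm.Homeo}. Does CH imply that $\Homeo(\nu X)\neq\QI(X)$?
\end{problem}

\end{document}
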